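\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\act}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
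\DeclareMathOperator{\Ent}{Ent}

\title[Cartan subalgebras for Bernoulli actions]{On the uniqueness of Cartan subalgebras\\ for Bernoulli actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $\Gamma$ is any non-amenable countable group and $\Gamma\act X$ is a Bernoulli action, or a free quotient of one, then $L^\infty X$ is the only Cartan subalgebra of $L^\infty X\rtimes\Gamma$, up to unitary conjugacy. This settles a conjecture of Popa. It follows that the II$_1$ factor of such an action determines its orbit equivalence relation, and that the action is W$^*$-superrigid as soon as it is orbit equivalence superrigid. The proof uses the malleable deformation of the action to turn singular states into normal ones. It needs no rigidity or approximation property of $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}

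A free ergodic measure preserving (m.p.) action $\Gamma\act X$ of an infinite countable group on a probability space gives rise to a II$_1$ factor $L^\infty X\rtimes\Gamma$. In it, $L^\infty X$ is a {\it Cartan subalgebra}: it is maximal abelian and its normalizer generates the factor. Two actions are {\it orbit equivalent} (OE) exactly when some isomorphism of their factors matches these subalgebras (\cite{Si}, \cite{FM}). So the factor determines the orbit structure whenever it has only one Cartan subalgebra up to unitary conjugacy. Uniqueness always fails for amenable groups, and Connes and Jones showed that it can fail for non-amenable ones (\cite{CJ}).

Bernoulli actions $\Gamma\act(X_0,\mu_0)^\Gamma$ have been the main testing ground for this circle of questions. Popa discovered their malleability, and he played it against property (T) in \cite{P2}, \cite{P3} and against spectral gap in \cite{P4}. He obtained OE superrigidity theorems, in which nothing is assumed about the second action. His theorems on isomorphisms of factors needed a hypothesis on each of the two actions. He conjectured that this difference is only apparent, and that {\it for every non-amenable $\Gamma$ the factor of a Bernoulli $\Gamma$-action has a unique Cartan subalgebra} (see \cite{P5}).

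Two lines of work bear on the conjecture; see \cite{I3} for a survey. The first concerns Cartan subalgebras that come from a second crossed product decomposition. Ioana proved uniqueness among these for Bernoulli actions of ICC property (T) groups (\cite{I1}). This was extended to ICC groups having an infinite normal subgroup with non-amenable centralizer (\cite{IPV}) and to mixing Gaussian actions (\cite{Bo}). The proofs need a rigid part in $\Gamma$, as well as the comultiplication attached to the second decomposition, which a general Cartan subalgebra does not provide. The second line, opened by Ozawa and Popa (\cite{OP}), treats all Cartan subalgebras but relies on negative curvature and, directly or through an auxiliary group, on weak amenability. It covers arbitrary actions of free and hyperbolic groups (\cite{PV1}, \cite{PV2}), free products (\cite{I2}), central quotients of braid groups (\cite{CIK}) and certain relatively hyperbolic groups (\cite{CTY}). None of these results decides the conjecture for $\mathbb F_2\times\mathbb Z$, $\mathbb Z\wr\mathbb F_2$ or $SL(3,\mathbb Z)$.

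We prove the conjecture in full, and for quotients as well.

\begin{theorem}[Unique Cartan decomposition]\label{main}
Let $\Gamma$ be a non-amenable countable group and let $\Gamma\act X$ be a free quotient of a Bernoulli action, for instance a Bernoulli action with any non-trivial standard base. Then every Cartan subalgebra of $L^\infty X\rtimes\Gamma$ is unitarily conjugate to $L^\infty X$.
\end{theorem}

The classification of these factors thus becomes a problem in ergodic theory. We write $\cR_\Gamma$ for the orbit equivalence relation.

\begin{corollary}[Isomorphism of factors implies OE]\label{cor1}
Let $\Gamma\act X$ be as in Theorem \ref{main}, let $\Lambda\act Y$ be any free ergodic m.p. action, and let $s>0$. Then $L^\infty Y\rtimes\Lambda\simeq(L^\infty X\rtimes\Gamma)^s$ if and only if $\cR_\Lambda\simeq\cR_\Gamma^s$. The fundamental group of $L^\infty X\rtimes\Gamma$ equals that of $\cR_\Gamma$, and it is trivial if some $\ell^2$-Betti number of $\Gamma$ is finite and non-zero.
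\end{corollary}

For example, if $\Gamma$ is non-amenable, then $L(\mathbb Z\wr\Gamma)\simeq L(\mathbb Z\wr\Lambda)$ if and only if $\Gamma\act\mathbb T^\Gamma$ and $\Lambda\act\mathbb T^\Lambda$ are OE. An action is called {\it W$^*$-superrigid} (resp. {\it OE superrigid}) if it is conjugate to every free ergodic m.p. action that has an isomorphic factor (resp. orbit equivalence relation).

\begin{corollary}[W$^*$-superrigidity]\label{cor2}
An action as in Theorem \ref{main} is W$^*$-superrigid if and only if it is OE superrigid. In particular, let $\Gamma$ be non-amenable with no non-trivial finite normal subgroup. Its non-trivial Bernoulli actions are W$^*$-superrigid provided $\Gamma$ is measure equivalent to one of the following:

$1^\circ$. A group to which the cocycle superrigidity theorems for Bernoulli actions in \cite{P3} or \cite{P4} apply.

$2^\circ$. An inner amenable group.

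$3^\circ$. A group whose von Neumann algebra is $L^2$-rigid.
\end{corollary}

Theorem \ref{main} is deduced from the following result, in which $\prec$ is Popa's intertwining relation.

\begin{theorem}[Position of normalized abelian subalgebras]\label{tech}
Let $\Gamma$ be non-amenable and let $M=A\rtimes\Gamma$ be the factor of its Bernoulli action with diffuse base. Let $B\subset M$ be an abelian von Neumann subalgebra and $M_0$ the von Neumann algebra generated by its normalizer. If $L\Gamma\subset M_0$ and $M_0'\cap M=\mathbb C$, then $B\prec A$ or $B\prec L\Gamma$.
\end{theorem}

As in \cite{OP} and \cite{PV1}, the plan is to construct vectors that are almost invariant under the normalizer of $B$ and to confront them with spectral gap. There the vectors come from weak amenability. Here they come from the malleable deformation $\alpha_t$, which turns certain singular states into normal states. The densities of these states have square roots, and for small $t$ the square roots inherit the symmetries of the original states. The smoothing rests on an inequality about influences, Theorem \ref{infl}, obtained by following a Fuglede--Kadison determinant along a Brownian motion. The inequality was suggested by the principle that singular spectrum carries no entropy (\cite{H}, \cite{Se}; compare \cite{BS}), and its proof is in the spirit of stochastic localization (\cite{E}).

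Let $\kappa$ be the joint spectral measure of $A$ and $B$, acting on the two sides of $L^2M$. It is either absolutely continuous or singular with respect to the product measure. In the first case the plan works directly. In the second we smooth the Koopman representation of $\kappa$ instead, and we can only do so over a finite dimensional subalgebra $P\subset B$, which the normalizer does not preserve. But the relative entropy of the smoothed state is, after a small truncation, at most a constant times $\log\log\dim P$. Passing from $P$ to $P\vee uPu^*$ raises $\log\log\dim P$ by at most $\log2$. So for a suitable $P$ this passage gains only a bounded amount of entropy, for all $u$ in a given finite part of the normalizer. Lieb's triple matrix inequality converts the bounded gain into a uniform overlap between the states attached to $P$ and $uPu^*$, which is enough.

Section 2 introduces $\kappa$. Section 3 contains the spectral gap argument and Section 4 the influence inequality. The absolutely continuous case is treated in Section 5 and the singular case in Sections 6--8. The results stated above are derived at the end of Section 8, and Section 9 contains some comments.

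\section{The joint spectral measure}

Let $\Omega=\mathbb R^\Gamma$, with the product $\mu$ of standard Gaussian measures and the shift $(gx)_h=x_{g^{-1}h}$. Put $A=L^\infty\Omega$, $M=A\rtimes\Gamma$, $\tilde A=L^\infty(\Omega\times\Omega)$ and $\tilde M=\tilde A\rtimes\Gamma\supset M$, with trace $\tau$ and canonical unitaries $u_g$. On any $\Gamma$-space we write $\sigma_g(f)=f\circ g^{-1}$. For $(x,x')\in\Omega\times\Omega$ and $0\le t<\pi/2$ let
$$x_t=(\cos t)x+(\sin t)x',\qquad \gamma=-(\sin t)x+(\cos t)x'.$$
These are independent with law $\mu$. The malleable deformation is the embedding $\alpha_t:M\to\tilde M$ given by $\alpha_t(a)=a(x_t)$ and $\alpha_t(u_g)=u_g$. The map $\phi_t=E_A\circ\alpha_t|_A$ is the Ornstein--Uhlenbeck operator. For $t>0$ it has norm $\cos t$ on $L^2\Omega\ominus\mathbb C$, it sends non-zero non-negative functions to a.e. positive ones, and it satisfies Nelson's inequality $\|\phi_tf\|_2\le\|f\|_{1+\cos^2t}$ (\cite{N}; \cite[Chapter I]{Sim}).

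By \cite[I, Section 2]{P2}, $B\prec N$ holds if and only if $L^2M$ has a non-zero $N$-$B$-subbimodule of finite dimension over $N$. It fails if and only if there are unitaries $b_n\in B$ with $\|E_N(mb_nm')\|_2\to0$ for all $m,m'\in M$.

From now on $\Gamma$, $B=L^\infty(Y,\nu)$ and $M_0$ are as in Theorem \ref{tech}. Let $\cD$ be the abelian von Neumann algebra on $L^2M$ generated by the left action of $A$ and the right action of $B$.

\begin{lemma}
After conjugating $B$ by a unitary of $L\Gamma$, the vector $\hat1$ is separating for $\cD$.
\end{lemma}

\begin{proof}
It suffices to find a unitary $w\in L\Gamma$ with $\hat w$ separating. Disintegrate $L^2M$ over the spectrum of $\cD$. Let $h_1,h_2,\dots$ list the real and imaginary parts of the $u_g$. They generate $L^2M$ as an $A$-module, so for a.e. $z$ some $\hat h_i(z)$ is non-zero. Take $h=\sum c_ih_i$, with $c_i$ independent and uniform in $[0,2^{-i}]$. By Fubini's theorem, almost surely $\hat h(z)\neq0$ for a.e. $z$. Then for a.e. $z$ the power series $\sum_n(is)^n\widehat{h^n}(z)/n!$ is a non-zero entire function of $s$. So $w=e^{ish}$ works for a.e. real $s$.
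\end{proof}

This conjugation changes neither $M_0$ nor the conclusion of Theorem \ref{tech}, and we assume it has been made. Then $\cD=L^\infty(Z,\kappa)$, where $Z=\Omega\times Y$ and
$$\int a(x)b(y)\,d\kappa=\tau(ab),\qquad a\in A,\ b\in B.$$
Write $\kappa=\int\kappa_x\,d\mu(x)$, with $\kappa_x$ a probability measure on $Y$. Fix a countable subgroup $\cG$ of the normalizer of $B$ that generates $M_0$. Left multiplication by $u_g$, and the unitaries $R_u\eta=\eta u^*$ for $u\in\cG$, normalize $\cD$. They induce commuting non-singular actions of $\Gamma$ and $\cG$ on $Z$, on the first and second coordinate respectively. We denote the automorphisms given by the second action by $\theta_u$, so that $\theta_u(b)=ubu^*$. Put
$$D_g=d(g\kappa)/d\kappa,\qquad D_u=d(u\kappa)/d\kappa .$$

\begin{lemma}\label{dich}
$1^\circ$. The measure $\kappa$ is either absolutely continuous or singular with respect to $\mu\times\nu$.

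$2^\circ$. If $B\not\prec A$, then $\sum_gD_g=\infty$ a.e.

$3^\circ$. For $u\in\cG$, the measures $\kappa$ and $u\kappa$ agree on the algebra $\cD^\Gamma$ of $\Gamma$-invariant functions.
\end{lemma}

\begin{proof}
An element of $\cD^\Gamma$ commutes with the left action of $M$, so it is right multiplication by some $c\in M$. Its integral is $\tau(c)$, and $\theta_u$ replaces $c$ by $ucu^*$. This gives $3^\circ$. Since $M_0'\cap M=\mathbb C$, it also shows that $\Gamma\times\cG$ is ergodic on $(Z,\kappa)$. As $\Gamma\times\cG$ preserves $\mu\times\nu$, we get $1^\circ$. For $Z_0\subset Z$, the $A$-$B$-bimodule $1_{Z_0}L^2M$ has $A$-dimension $\sum_g\langle1_{Z_0}\hat u_g,\hat u_g\rangle=\int_{Z_0}\sum_gD_g\,d\kappa$. This gives $2^\circ$.
\end{proof}

Fix an increasing sequence of finite dimensional unital $*$-subalgebras $P^{(k)}\subset B$ whose union $B_0$ is weakly dense and $\cG$-invariant. By a {\it partition} we mean a finite dimensional unital $*$-subalgebra $P\subset B_0$. We write $|P|$ for its dimension, $p_j$ for its minimal projections, and $k_j=E_A(p_j)$. Thus $k_j(x)=\kappa_x(p_j)$.

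\begin{lemma}\label{hyper}
If $\kappa$ is singular and $t>0$, then $\sum_j\|\phi_t(k_j^{1/2})\|_2^2\to0$ along the partitions $P^{(k)}$.
\end{lemma}

\begin{proof}
We have $\sum_j\|k_j^{1/2}\|_2^2=1$. By the inequalities of Nelson and H\"older, the sum in the statement is at most $(\sum_j\|k_j^{1/2}\|_1^2)^\vartheta$ for some $\vartheta=\vartheta(t)>0$. Moreover
$$\sum_j\|k_j^{1/2}\|_1^2\le\int\sum_j\big(\kappa_x(p_j)\nu(p_j)\big)^{1/2}d\mu(x).$$
The integrand is at most $1$, and it tends to $0$ a.e. because $\kappa_x\perp\nu$.
\end{proof}

\section{Spectral gap and embedding into $L\Gamma$}

We realize $m\in M$ as a field of operators $m(x)$ on $\ell^2\Gamma$, by
\begin{equation}\label{matrix}
a(x)\delta_g=a(g^{-1}x)\delta_g,\qquad u_h(x)\delta_g=\delta_{gh^{-1}} .
\end{equation}
Then $E_A(m)(x)=\langle m(x)\delta_e,\delta_e\rangle$. More generally, let $\cM_k$ be the von Neumann algebra of bounded fields $T(x)$ on $\ell^2(\Gamma^k)$ with $T(gx)=\lambda_gT(x)\lambda_g^*$, where $\lambda$ is diagonal left translation. It has a semifinite trace $\Tr$, obtained by integrating the sum of the diagonal entries at the points $(e,g_2,\dots,g_k)$. We have $\cM_1=M$, and $\cM_2$ contains the fields $m(x)\otimes m'(x)$, denoted $m\otimes m'$.

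The space $\cH_k=L^2(\cM_k,\Tr)$ consists of $\Gamma$-invariant kernels $\eta(x;g_1,\dots,g_{2k})$. Letting $m(x)$ act in the variable $g_i$ gives commuting representations $\pi_1,\dots,\pi_{2k}$ of $M$. The first $k$ are left multiplications. If $\bar m$ is the entrywise conjugate of $m$, then $\pi_{k+i}(\bar m)$ is right multiplication by $m^*$ in the $i$-th leg.

Identify the Gaussian line with $\{\pm1\}^{\mathbb N}$ as a measure space, so that $\Omega=\{\pm1\}^I$ with $I=\Gamma\times\mathbb N$. For finite $S\subset I$ let $w_S\in A$ be the product of the coordinates in $S$. Let $\cA\subset M$ be the C$^*$-algebra generated by the $w_S$ and the $u_g$. The space $\cH_k$ has an orthonormal basis indexed by the $\Gamma$-orbits of tuples $(S;g_1,\dots,g_{2k})$. On this basis, $\pi_i(u_h)$ replaces $g_i$ by $g_ih^{-1}$, and $\pi_i(w_T)$ replaces $S$ by $S\triangle g_iT$.

Let $\rho$ be a unitary representation of $\cG$ on a Hilbert space $\cK$, and let $\cE=(\cH_k\otimes\cK)^\omega$ be an ultrapower. Let $z_i$ be the central projection of $\pi_i(\cA)''\subset\mathbb B(\cE)$ onto the vectors whose functional on $\cA$ has a normal extension to $M$. On $z_i\cE$ the representation $\pi_i|_\cA$ extends normally to $M$, and {\it on $z_i\cE$ the symbol $\pi_i$ will denote this extension}. It need not agree with the coordinatewise action of $M$. On $\cE^{\rm nor}=z_1\cdots z_{2k}\cE$ we get a unitary representation of $\cG$,
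$$\Pi(u)=\rho(u)\prod_{i=1}^k\pi_i(u)\pi_{k+i}(\bar u).$$
Finally, let $\cE^{\rm far}$ consist of the vectors that are annihilated, for every $h\in\Gamma$, by the projection onto $\{g_1^{-1}g_2=h\}$. It is invariant under all the $\pi_i(\cA)$.

\begin{proposition}\label{gap}
Let $\eta\in\cE^{\rm nor}$ be non-zero and $\Pi(\cG)$-invariant. Assume one of the following:

$(a)$ For every unitary $b\in B$ there is a unitary $W$ on $\cK$ with $\pi_1(b)\eta=(1\otimes W)\eta$.

$(b)$ We have $\eta\in\cE^{\rm far}$, and $\pi_1(b)\eta=\pi_2(b)\eta$ for all $b\in B$.

\noindent Then $B\prec L\Gamma$.
\end{proposition}

The first step of the proof is Popa's spectral gap argument (\cite{P4}, \cite{CI}), carried out with the uniform measure on $S$ in the manner of Ozawa's treatment of wreath products (\cite{O}).

\begin{proof}
{\it Step 1.} Let $\mathsf l_d$ be the projection onto $\{|S|\le d\}$, and let $\mathsf l=\sup_d\mathsf l_d$ in $\mathbb B(\cE)$. It commutes with $\rho$ and with all the $\pi_i(\cA)$. We claim that $\mathsf l\eta=\eta$.

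View $f\in\ell^\infty\Gamma$ as a function on $I$. Let $\Theta(f)$ be the diagonal operator with entries $|S|^{-1}\sum_{s\in S}f(g_1^{-1}s)$, and $0$ when $S=\emptyset$. It commutes with $\rho$, with $\mathsf l$, and with $\pi_i(u_h)$ for $i\ge2$. Moreover
$$\pi_1(u_h)\Theta(f)\pi_1(u_h)^*=\Theta(\sigma_hf),\qquad \lim_{d\to\infty}\|[\Theta(f),\pi_i(w_T)](1-\mathsf l_d)\|=0,$$
the limit because $\pi_i(w_T)$ changes at most $|T|$ points of $S$. Let $\mathcal C$ be the algebra of operators on $(1-\mathsf l)\cE^{\rm nor}$ that commute with $\rho$ and with $\pi_i$ for $i\geq 2$. It contains $\pi_1(M)$, and the compression of $\Theta$ is a unital, positive, $\Gamma$-equivariant map into $\mathcal C$.

The vector $(1-\mathsf l)\eta$ is $\Pi(\cG)$-invariant. So its functional $\varphi$ on $\mathcal C$ satisfies $\varphi(\pi_1(u)X)=\varphi(X\pi_1(u))$ for $u\in\cG$ and $X\in\mathcal C$. By normality this holds for all $u\in M_0$, in particular for $u=u_h$. Hence $\varphi\circ\Theta$ is a positive invariant functional on $\ell^\infty\Gamma$. As $\Gamma$ is non-amenable it vanishes, which proves the claim.

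{\it Step 2.} The commuting projections onto $\{s\in g_1^{-1}S\}$, $s\in I$, define a spectral measure on $2^I$ with values in $\mathbb B(\cE)$. Let $\mathsf e$ be its atom at $\emptyset$. Its atom at a finite set $T$ is $\pi_1(w_T)\mathsf e\pi_1(w_T)$. On $\mathsf l_d\cE$ the measure is carried by the sets of size at most $d$. So by Step 1
\begin{equation}\label{expand}
\eta=\sum_T\pi_1(w_T)\eta_T,\qquad\eta_T=\mathsf e\pi_1(w_T)\eta .
\end{equation}
The projection $\mathsf e$ commutes with the $\pi_1(u_h)$, and
\begin{equation}\label{jones}
\mathsf e\pi_1(m)\mathsf e=\pi_1(E_{L\Gamma}(m))\mathsf e
\end{equation}
for $m\in\cA$. If $\zeta\in z_1\cE$, then the functional of $\mathsf e\zeta$ on $C^*_r\Gamma$ is dominated by that of $\zeta$, so it is normal. By \eqref{jones}, $\mathsf e\zeta\in z_1\cE$. Thus $\mathsf e$ commutes with $z_1$, and \eqref{jones} holds on $z_1\cE$ for all $m\in M$.

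The projection $\mathsf e$ commutes with $1\otimes W$. On $\cE^{\rm far}$ it also commutes with $\pi_2(\cA)$, hence with $\pi_2(\cA)''$. So either hypothesis gives
$$\|\mathsf e\pi_1(w_Tb)\eta\|=\|\eta_T\|$$
for every unitary $b\in B$. If $B\not\prec L\Gamma$, take unitaries $b_n\in B$ with $\|E_{L\Gamma}(w_Tb_nw_{T'})\|_2\to0$ for all $T,T'$. By \eqref{expand} and \eqref{jones}, the left side tends to $0$ along $b_n$. Then every $\eta_T$ is zero, a contradiction.
\end{proof}

\section{An influence inequality}

Let $\Gamma\act W$ be an m.p. action on a probability space. Write $L^\infty W[\Gamma]$ for the finite Fourier sums in $L^\infty W\rtimes\Gamma$, with the norm of that algebra, and $E_W$ for the expectation onto $L^\infty W$. A {\it covariant representation} is a normal representation of $L^\infty W$ together with a unitary representation of $\Gamma$ implementing the action. The {\it coefficients} $c_g\in L^1W$ of a vector $\xi$ are defined by $\langle au_g\xi,\xi\rangle=\int ac_g$. We write $|\xi|^2=c_e$.

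\begin{definition}
The vector $\xi$ is {\it tempered} if there are $Q_n\in L^1(L^\infty W\rtimes\Gamma)_+$ with $\|E_W(u_gQ_n)-c_g\|_1\to0$ for all $g\in\Gamma$.
\end{definition}

In that case $E_W(vQ_nv^*)\to|v\xi|^2$ in $L^1$ for every $v\in L^\infty W[\Gamma]$. Hence $\|v\xi\|\le\|v\|\|\xi\|$. The vector $v\xi$ is again tempered, and norm limits of tempered vectors are tempered.

Now let $W=V\times\Omega$, where $\Gamma\act V$ is any m.p. action, and let $\gamma_h$ be the coordinates of the second factor. A {\it test function} is a measurable $\chi:W\to[0,1]$ which depends on the point of $V$ and on finitely many $\gamma_h$, and is smooth in the latter, with bounded derivatives. Any measurable $W\to[0,1]$ is an $L^1$-limit of test functions having the same conditional expectation $E_V$. To see this, condition on $V$ and finitely many $\gamma_h$, and apply an Ornstein--Uhlenbeck operator in these variables.

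The next result says roughly the following. An average of a tempered vector over $1/\eps$ sites, with weights that do not depend on $\gamma$, cannot detect a few given coordinates $\gamma_h$. This remains true for a family of $n$ vectors as long as $\log n$ is small compared with $1/\eps$.

\begin{theorem}[Influence inequality]\label{infl}
Let $\xi_1,\dots,\xi_n$ be tempered vectors for $\Gamma\act V\times\Omega$ with $\sum\|\xi_j\|^2\le1$. Let $v_j\in L^\infty V[\Gamma]$ be contractions with $E_V(v_jv_j^*)\le\eps$, and put $\varrho_j=|v_j\xi_j|^2$. Let $\chi_j$ be test functions that involve only the $\gamma_h$ with $h$ in a finite set $K$ and satisfy $|\partial_h\chi_j|\le L$. Then
$$\sum_j\int\chi_j\min(\varrho_j,\eps^{-1})\le\sum_j\int E_V(\chi_j)\varrho_j+\eps+2L|K|\big(\eps+\eps\log(1+n\eps^{-3})\big)^{1/2}.$$
\end{theorem}

\begin{proof}
Both sides are $L^1$-continuous in $\varrho_j$. So we may assume that $\varrho_j=E_W(v_jQ_jv_j^*)$, where $Q_j\in L^\infty W[\Gamma]$ is positive with trace $\tau_j=\|\xi_j\|^2$, and its Fourier coefficients are linear combinations of test functions.

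Realize $\gamma_h$ as the value at time $1$ of a Brownian motion $\gamma_h(s)$, independently for different $h$. A subscript $s$ denotes conditional expectation given $V$ and the paths up to time $s$. Thus $df_s=\sum_h(\partial_hf)_s\,d\gamma_h(s)$.

Fix $j$ and drop it from the notation. View $Q$ as a random matrix on $\ell^2\Gamma$, as in \eqref{matrix}. The matrix $H^h_s=(\partial_hQ)_s$ has finitely many non-zero entries. For a polynomial $p$ put $p''(Q;H)=\frac{d^2}{dr^2}p(Q+rH)|_{r=0}$. By It\^o's formula, for any fixed $h$,
$$\frac{d}{ds}\EE\langle p(Q_s)\delta_e,\delta_e\rangle=\frac12\sum_{g}\EE\langle p''(Q_s;H^{g^{-1}h}_s)\delta_e,\delta_e\rangle=\frac12\sum_g\EE\langle p''(Q_s;H^h_s)\delta_g,\delta_g\rangle .$$
The second equality holds term by term, by $\Gamma$-invariance. The last sum is the expectation of an ordinary trace. The identity extends to $p(r)=\log(1+r/a)$, $a>0$, by expanding in a power series around $r=\|Q\|$. For this $p$ the trace of $p''(Q_s;H^h_s)$ is
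$$-\big\|(a+Q_s)^{-1/2}H^h_s(a+Q_s)^{-1/2}\big\|_{HS}^2 .$$
Also, $\EE\langle p(Q_s)\delta_e,\delta_e\rangle$ is non-negative at $s=1$, and at $s=0$ it is at most $\log(1+\tau_j/a)$ by Jensen's inequality.

The vector $\psi=v^*\delta_e$ depends only on the point of $V$. It satisfies $\|\psi\|^2\le\eps$, $\langle Q_s\psi,\psi\rangle=\varrho_s$ and $\langle H^h_s\psi,\psi\rangle=(\partial_h\varrho)_s$. Testing the Hilbert--Schmidt norm on $(a+Q_s)^{1/2}\psi$, we obtain
\begin{equation}\label{logdet}
\frac12\,\EE\int_0^1\frac{(\partial_h\varrho)_s^2}{(a\eps+\varrho_s)^2}\,ds\le\log(1+\tau_j/a).
\end{equation}

Let $T=T_j$ be the first time at which $\varrho_s\ge\eps^{-2}$, with $T=1$ if there is none. For $0<r\le\eps^{-2}$ we have
$$\int_0^{\eps^{-3}}\frac{da}{(a\eps+r)^2}\ge\frac1{2\eps r},\qquad \int_0^{\eps^{-3}}\log(1+\tau_j/a)\,da\le\tau_j+\tau_j\log(1+\eps^{-3}/\tau_j).$$
Integrate \eqref{logdet} over $0<a<\eps^{-3}$ and sum over $j$. By concavity of the logarithm,
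$$\sum_j\EE\int_0^{T_j}\frac{(\partial_h\varrho_j)_s^2}{(\varrho_j)_s}\,ds\le4\eps\big(1+\log(1+n\eps^{-3})\big)=:\delta^2 ,$$
with the convention $0/0=0$. Since $\sum_j\EE\varrho_j\le1$, the Cauchy--Schwarz inequality gives $\sum_j\EE\int_0^{T_j}|(\partial_h\varrho_j)_s|\,ds\le\delta$. It\^o's product rule then yields
$$\sum_j\EE\big[\chi_j(\varrho_j)_{T_j}\big]\le\sum_j\EE\big[E_V(\chi_j)\varrho_j\big]+L|K|\delta .$$
Finally, $\chi_j\min(\varrho_j,\eps^{-1})\le\chi_j(\varrho_j)_{T_j}+\eps^{-1}1_{\{T_j<1\}}$, and $\mathbb P(T_j<1)\le\eps^2\EE\varrho_j$ by Doob's inequality.
\end{proof}

\section{Proof in the absolutely continuous case}

\begin{proposition}\label{ac}
If $\kappa\ll\mu\times\nu$, then $B\prec L\Gamma$.
\end{proposition}

\begin{proof}
Suppose $B\not\prec L\Gamma$ and fix $t>0$. We first show that
$$\psi_t(m\otimes b)=\tau(\alpha_t(m)b)$$
defines a normal state on $M\overline\otimes B$.

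Let $W=\Omega\times\Omega\times Y$ with the product measure, $\Gamma$ acting trivially on $Y$. In the coordinates $(x_t,y)$ and $\gamma$ we have $W=V\times\Omega$, where $L^\infty V\rtimes\Gamma=\alpha_t(M)\overline\otimes B$. Since $\kappa\ll\mu\times\nu$, the left action of $\tilde M$ and the right action of $B$ make $L^2\tilde M$ a covariant representation of $\Gamma\act W$. For a partition $P$, the positive element $\sum_j\tau(p_j)^{-1}p_j\otimes p_j$ of $\tilde M\overline\otimes B$ has coefficients $({\rm id}\otimes E_P)(c_g)$, where the $c_g$ are the coefficients of $\hat1$. So $\hat1$ is tempered. As it is cyclic, every vector is tempered.

In particular the norm closure of $L^\infty V[\Gamma]$ acts on $L^2\tilde M$. Let $e$ be the projection onto the part of this representation that is disjoint from the standard representation of $\alpha_t(M)\overline\otimes B$. On the range of $1-e$ the representation is normal.

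Let $\zeta$ be a unit vector in the range of $e$. By disjointness and Kaplansky's theorem there are contractions $v_n\in L^\infty V[\Gamma]$ with $\|v_n\|_2\to0$ and $v_n\zeta\to\zeta$. Multiplying on the left by projections of $L^\infty V$ that tend to $1$, we may assume that $\|E_V(v_nv_n^*)\|\to0$. Theorem \ref{infl}, for a single vector, gives $\int\chi|\zeta|^2\le\int E_V(\chi)|\zeta|^2$ for every test function $\chi$. Replacing $\chi$ by $1-\chi$ gives equality. So $\langle a\zeta,\zeta\rangle=0$ for all $a\in\tilde A\ominus\alpha_t(A)$. The range of $e$ is invariant under the $u_g$, so polarization gives
\begin{equation}\label{prod}
\zeta_1\zeta_2^*\in L^1(\alpha_t(M))\quad\text{for all }\zeta_1,\zeta_2\in eL^2\tilde M .
\end{equation}

Right multiplication by $u\in\cG$ implements a trace preserving automorphism of $L^\infty V[\Gamma]$, so it commutes with $e$. Thus $e$ is $L\Gamma$-$M_0$-bimodular. The vector $z=e\hat1$ therefore commutes with the $u_g$, and it lies in $\ell^2\Gamma$ because the action on $\Omega\times\Omega$ is mixing. So $e$ preserves $\ell^2\Gamma$, and $z$ is a central projection of $L\Gamma$. For $m\in M_0$, apply \eqref{prod} to $zm$ and $z$. We get $zmz\in\alpha_t(M)\cap M=L\Gamma$. If $z\neq0$ this means that $M_0\prec L\Gamma$, whence $B\prec L\Gamma$. So $z=0$ and $\psi_t$ is normal.

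Let $\eta_t\in L^2M\otimes L^2B$ be the square root of the density of $\psi_t$. For $u\in\cG$, the state $\psi_t\circ\Ad(u^*\otimes u^*)$ is given by the vector $\alpha_t(u)u^*$, which lies in the range of $1-e$. By the Powers--St\o rmer inequality,
$$\|\Ad(u\otimes u)\eta_t-\eta_t\|_2^2\le2\|\alpha_t(u)-u\|_2 .$$
For $b\in B$ we have $\|(b\otimes1-1\otimes b)\eta_t\|_2=\|\alpha_t(b)-b\|_2$.

Let $t_n\to0$ and $\eta=(\eta_{t_n})_n$. We use Section 3 with $k=1$, $\cK=L^2B$ and $\rho(u)=\Ad u$. Since $\|\pi_i(m)\eta_t\|=\|m\|_2$ for all $m\in M$, the vector $\eta$ lies in $\cE^{\rm nor}$, and the normal and coordinatewise actions of $M$ agree on it. So $\eta$ is $\Pi(\cG)$-invariant and satisfies condition $(a)$ of Proposition \ref{gap}. Hence $B\prec L\Gamma$, a contradiction.
\end{proof}

\section{Smoothing the Koopman state}

In Sections 6--8 we assume that $\kappa$ is singular. Let $\tilde Z=Z\times\Omega$, with points $(x,y,x')$ and measure $\tilde\kappa=\kappa\times\mu$. The group $\Gamma$ acts on $x$ and $x'$, and $\cG$ acts on $y$. The Koopman operators $f\mapsto D_g^{1/2}\sigma_g(f)$ and multiplication by $\tilde A$ make $L^2\tilde Z$ a covariant representation of $\Gamma\act\Omega\times\Omega$. It commutes with multiplication by $B$. Let $\xi\in L^2\tilde Z$ be the constant function $1$.

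\begin{lemma}\label{temp}
For every projection $p\in B_0$, the vector $p\xi$ is tempered.
\end{lemma}

\begin{proof}
Its coefficient $c_g(x)=\int_pD_g^{1/2}d\kappa_x$ is the Hellinger affinity of the restrictions of $\kappa_x$ and $\kappa_{g^{-1}x}$ to $p$. By martingale convergence it is the $L^1$-limit, along $P=P^{(k)}$, of
$$c_g^P=\sum_{p_j\le p}\big(k_j\sigma_g(k_j)\big)^{1/2}.$$
Fix $s>0$ and regard $L^2\Omega\otimes L^2\Omega$ as a covariant representation of the first copy of $\Omega$. The vector $\bigoplus_{p_j\le p}\alpha_s(k_j^{1/2})$, in a multiple of this representation, has coefficients $\phi_s(c_g^P)$. By Lemma \ref{hyper}, its component in the copies of $L^2\Omega\otimes\mathbb C$ tends to $0$ in norm. The rest lies in a multiple of $L^2\Omega\otimes\ell^2\Gamma=L^2M$, since $L^2\Omega\ominus\mathbb C$ embeds in a multiple of the regular representation of $\Gamma$. So the family $(\phi_s(c_g))_g$ is a limit of coefficient families of elements of $L^1(M)_+\subset L^1(\tilde M)_+$. Now let $s\to0$.
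\end{proof}

Let $\cB=\bigcup_k(A\rtimes_{\max}\Gamma)\otimes P^{(k)}$, where $A\rtimes_{\max}\Gamma$ is the full C$^*$-crossed product. Let $\pi^t$ be the representation of $\cB$ on $L^2\tilde Z$ in which $\Gamma$ acts by the Koopman operators and $a\otimes b$ acts as multiplication by $a(x_t)b(y)$.

For a partition $P$, we give $M\otimes P=\bigoplus_jM$ the trace $\tr=\sum_j\tau$, and we denote by $E$ the expectation onto $A\otimes P$. When several partitions occur in a formula, $\tr$ refers to the finest one. A {\it density} is a positive $L^1$-element of trace $1$. Let $q_P=(\phi_t(k_j))_j\in A\otimes P$. For $t>0$ it is an a.e. positive density, namely that of the joint law under $\tilde\kappa$ of $x_t$ and the atom of $P$ containing $y$.

\begin{proposition}\label{ui}
Fix $t>0$. For every partition $P$ there is a density $Q_P$ on $M\otimes P$ with
$$\tr(Q_Pv)=\langle\pi^t(v)\xi,\xi\rangle,\qquad v\in A[\Gamma]\otimes P .$$
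It satisfies $E(Q_P)=q_P$, and
$$\lim_{r\to\infty}\ \sup_{\log|P|\le r}\ \tr(Q_P-r^3q_P)_+=0 .$$
\end{proposition}

\begin{proof}
Put $\psi(v)=\langle\pi^t(v)\xi,\xi\rangle$ and fix $\delta>0$. We claim that for all large $r$,
\begin{equation}\label{claim}
\log|P|\le r,\quad v\in A[\Gamma]\otimes P,\quad\|v\|\le1,\quad\tr(q_Pvv^*)\le2r^{-3}\ \Longrightarrow\ |\psi(v)|\le3\delta^{1/2}.
\end{equation}
We use Section 4 with $V$ the copy of $\Omega$ given by the coordinate $x_t$.

For a partition $P_0$, let $\chi_j$ be the indicator of $\{k_j(x)>\delta^{-1}\phi_t(k_j)(x_t)\}$. By Markov's inequality $E_V(\chi_j)\le\delta$. Moreover
$$\sum_j\int(1-\chi_j)k_j\le\delta^{-1/2}\sum_j\big\langle\phi_t(k_j^{1/2}),\phi_t(k_j)^{1/2}\big\rangle\le\delta^{-1/2}\Big(\sum_j\|\phi_t(k_j^{1/2})\|_2^2\Big)^{1/2}.$$
By Lemma \ref{hyper} we can fix $P_0$, and then replace the $\chi_j$ by test functions, so that
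$$E_V(\chi_j)\le\delta,\qquad\sum_j\int(1-\chi_j)k_j\le\delta .$$
These properties pass to any partition containing $P_0$, if each atom receives the test function of the atom of $P_0$ above it. The constants $K$ and $L$ do not change.

Let $P,v$ be as in \eqref{claim} and $\eps=r^{-2}$. Multiplying $v$ on the left by the indicator of $\{E(vv^*)\le\eps\}$ changes $\psi(v)$ by at most $(2/r)^{1/2}$. So we may assume $E(vv^*)\le\eps$. Replace $P$ by $P\vee P_0$, which has at most $|P_0|e^r$ atoms. With $\varrho_j=|\pi^t(v_j)p_j\xi|^2$ we have $|\psi(v)|\le\sum_j\int(\varrho_jk_j)^{1/2}$. Split the integrand using the weights $1-\chi_j$, $\chi_j1_{\{\varrho_j>1/\eps\}}$ and $\chi_j1_{\{\varrho_j\le1/\eps\}}$. Since $\sum_j\int\varrho_j\le1$ and $\sum_jk_j=1$, the Cauchy--Schwarz inequality gives
$$|\psi(v)|\le\delta^{1/2}+\eps^{1/2}+\Big(\sum_j\int\chi_j\min(\varrho_j,\eps^{-1})\Big)^{1/2}.$$
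By Lemma \ref{temp} and Theorem \ref{infl}, the last sum is at most $\delta+O(r^{-1/2})$. This proves \eqref{claim}.

By Lemma \ref{temp}, $\psi$ is a state on the norm closure of $A[\Gamma]\otimes P$ in $M\otimes P$. By \eqref{claim} it is $\|\cdot\|_2$-continuous on the unit ball, so it has a density $Q_P$. By Kaplansky's theorem, the conclusion of \eqref{claim} then holds for all contractions $v\in M\otimes P$ with $\tr(q_Pvv^*)\le r^{-3}$. The support projection $v$ of $(Q_P-r^3q_P)_+$ is such a contraction, and $\tr(Q_P-r^3q_P)_+\le\psi(v)$.
\end{proof}

\section{Partitions with bounded entropy gain}

Let $P\subset P'$ be partitions. Call $\beta\in(A\otimes P')_+$ a {\it splitting} if the squares of its components below each atom of $P$ add up to $1$. For two splittings, let $|\beta-\beta'|_P\in A\otimes P$ be the Euclidean distance between these unit vectors. The function
$$\ell(a,b)=\int_0^\infty\frac a{1+sa}\cdot\frac b{1+sb}\,ds,\qquad a,b\ge0,$$
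satisfies $\ell(a,b)\le(ab)^{1/2}$ by Cauchy--Schwarz. It is increasing and concave in $a$, so $|\ell(a,b)-\ell(a',b)|\le(|a-a'|b)^{1/2}$. For $F=\sum_gu_gF_g\in L^2(M\otimes P)$ and splittings $\beta_1,\beta_2$, define
$$\cS_{\beta_1,\beta_2}(F)=\int_0^\infty\frac{\beta_1}{1+s\beta_1}F\frac{\beta_2}{1+s\beta_2}\,ds=\sum_gu_g\,\ell(\sigma_g^{-1}\beta_1,\beta_2)F_g\ \in L^2(M\otimes P').$$
The bounds on $\ell$ show that this map is a contraction and that
\begin{equation}\label{schur}
\|\cS_{\beta_1,\beta_2}(F)-\cS_{\beta_1',\beta_2'}(F)\|_2\le\tr(|\beta_1-\beta_1'|_PFF^*)^{1/2}+\tr(|\beta_2-\beta_2'|_PF^*F)^{1/2}.
\end{equation}
We abbreviate $\cS_{\beta,\beta}$ to $\cS_\beta$. It preserves positivity.

For the moment let $Q_{P'}$ be any density on $M\otimes P'$ for which $q_{P'}=E(Q_{P'})$ is a.e. positive. Let $Q_P$ and $q_P$ be the densities of the restrictions to $M\otimes P$, obtained by adding components. Define
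$$\beta_{P,P'}=(q_{P'}/q_P)^{1/2},\qquad G_{P,P'}=\cS_{\beta_{P,P'}}(Q_P^{1/2}).$$
If a second such density is at $L^1$-distance $\eps$ from the first, and $\beta',G'$ are attached to it, then
\begin{equation}\label{cont}
\tr(q_P|\beta-\beta'|_P^2)\le\tr(q_P|\beta^2-\beta'^2|)\le2\eps,\qquad\|G-G'\|_2\le\eps^{1/2}+2(2\eps)^{1/4}.
\end{equation}
The last bound follows from \eqref{schur} and the Powers--St\o rmer inequality.

For positive invertible elements put $\Ent(Q|q)=\tr(Q(\log Q-\log q))$. This relative entropy is jointly convex, and it is non-negative on densities (see \cite{OhP}). If $Q_P$ is bounded and invertible, let
$$C(P)=\Ent(Q_P|q_P)\ge0 .$$
The next lemma is a variant of the recovery inequality of Sutter, Berta and Tomamichel (\cite{SBT}).

\begin{lemma}\label{lieb}
Assume that $Q_{P'}$ is bounded and invertible and that $C(P')-C(P)\le9$. If $T\in M\otimes P'$ is a projection with $\tr(TQ_{P'})\ge1/3$, then $\|TG_{P,P'}T\|_2\ge e^{-18}$.
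\end{lemma}

\begin{proof}
Write $\beta,G$ for $\beta_{P,P'},G_{P,P'}$, and let $H=\frac12\log Q_P+\log\beta$. For every positive invertible $X\in M\otimes P'$ we have Lieb's inequality (\cite{L})
\begin{equation}\label{triple}
\Phi(X):=\tr\exp(H+\log X)\le\tr(GX).
\end{equation}
We recall the proof, following \cite{Tr}, since it applies in any finite von Neumann algebra. One has $\Phi(X)=\max_{Q>0}[\tr(QH)+\tr Q-\Ent(Q|X)]$, so $\Phi$ is concave. It is also homogeneous, hence $\Phi(X)\le\frac d{ds}\Phi(\beta^{-1}+sX)|_{s=0}$. The derivative equals $\int_0^\infty\tr(Q_P^{1/2}(\beta^{-1}+s)^{-1}X(\beta^{-1}+s)^{-1})\,ds=\tr(GX)$.

Let $F'=Q_{P'}^{1/2}$ and take $X=e^{18}TF'T+(1-T)F'(1-T)$. The operator $TF'T+(1-T)F'(1-T)$ commutes with $T$ and dominates $F'/2$. So $\log X\ge18T+\log F'-\log2$. By \eqref{triple} and the Gibbs variational inequality,
\begin{align*}
\log\tr(GX)&\ge\tr\big(Q_{P'}(H+\log X-\log Q_{P'})\big)\\
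&\ge18\tr(TQ_{P'})-\tfrac12\big(C(P')-C(P)\big)-\log2\ \ge\ \log2 .
\end{align*}
On the other hand, $\tr(GX)\le e^{18}\|TGT\|_2+1$.
\end{proof}

The first part of the next lemma is due to Datta and Renner (\cite{DR}). The second is a weak form of Frenkel's formula (\cite{Fr}).

\begin{lemma}\label{trunc}
Let $Q,q$ be densities and put $e(s)=\tr(Q-sq)_+$.

$1^\circ$. For each $s>0$ there is $Q'$ with $0\le Q'\le sq$ and $\|Q-Q'\|_1\le3e(s)^{1/2}$.

$2^\circ$. If $Q$ and $q$ are bounded and invertible, then $\Ent(Q|q)\le4+4\int_1^\infty e(s)\,ds/s$.
\end{lemma}

\begin{proof}
As $Q\le sq+(Q-sq)_+$, there are contractions $a,b$ with
$$Q^{1/2}=s^{1/2}aq^{1/2}+b(Q-sq)_+^{1/2}.$$
For $1^\circ$ take $Q'=sq^{1/2}a^*aq^{1/2}$. For $2^\circ$ let $\Delta\eta=Q\eta q^{-1}$ on $L^2$, and let $p_s$ be the spectral projection of $\Delta$ for $(s^2,\infty)$. Since $\Delta^{1/2}(aq^{1/2})=Q^{1/2}a$, we have $\|p_s(aq^{1/2})\|_2\le1/s$. Hence $\|p_sQ^{1/2}\|_2^2\le2/s+2e(s)$. It remains to note that
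$$\Ent(Q|q)=\langle(\log\Delta)Q^{1/2},Q^{1/2}\rangle\le2\int_1^\infty\|p_sQ^{1/2}\|_2^2\,\frac{ds}s.\qedhere$$
\end{proof}

We return to the densities $Q_P$ of Proposition \ref{ui}. What matters in the next statement is that the constant does not depend on $t$, $\cF$ or $P_0$.

\begin{proposition}\label{double}
Let $t>0$, let $\cF\subset\cG$ be finite and let $P_0$ be a partition. There is a partition $P\supset P_0$ with the following property. If $u\in\cF$, $P'=P\vee\theta_uP$, and $T\in M\otimes P'$ is a projection with $\tr(TQ_{P'})\ge2/5$, then $\|TG_{P,P'}T\|_2\ge e^{-19}$.
\end{proposition}

\begin{proof}
We may assume that $1\in\cF$ and $|\cF|\ge2$. For an integer $N$, which will tend to infinity, put
$$P_*=\bigvee_{w\in\cF^N}\theta_wP_0,\qquad r_1=2^N(1+\log|P_0|),\qquad r_2=|\cF|^N(1+\log|P_0|).$$
Then $\log|P_*|\le r_2$. By Proposition \ref{ui} and Lemma \ref{trunc}, the density $Q_{P_*}$ is within $o(1)$ of a positive element dominated by $r_2^3q_{P_*}$. Add a very small scalar to this element and to $q_{P_*}$, and normalize. We obtain bounded invertible densities $\tilde Q\in M\otimes P_*$ and $\bar q\in A\otimes P_*$ with
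$$\|\tilde Q-Q_{P_*}\|_1=o(1),\qquad\tilde Q\le2r_2^3\bar q,\qquad q_{P_*}\le2\bar q .$$
For $P\subset P_*$ let $\tilde Q_P$ and $\bar q_P$ be their restrictions, and compute $C(P)$ from $\tilde Q_P$.

Suppose $\log|P|\le r_1$. The function $\tr(\tilde Q_P-s\bar q_P)_+$ is always at most $1$, and it vanishes for $s\ge2r_2^3$. By Proposition \ref{ui} it is $o(1)$ for $s\ge2r_1^3$, uniformly in $P$. Since $\Ent(\tilde Q_P|\bar q_P)=C(P)+\Ent(E(\tilde Q_P)|\bar q_P)$, Lemma \ref{trunc} gives
$$C(P)\le\Ent(\tilde Q_P|\bar q_P)\le4+4\log(2r_1^3)+o(\log r_2)=(12\log2)N+o(N).$$
This is less than $9N$ for large $N$.

Starting from $P_0$, set $P_{i+1}=P_i\vee\theta_uP_i$ as long as some $u\in\cF$ makes $C(P_{i+1})-C(P_i)>9$. For $i\le N$ we have $P_i\subset P_*$ and $\log|P_i|\le r_1$. So the process stops at some $P=P_i$ with $i<N$. Lemma \ref{lieb} then applies to $\tilde Q$ and $P\subset P\vee\theta_uP$, for every $u\in\cF$. For large $N$, the estimate \eqref{cont} transfers its conclusion from $\tilde Q$ to $Q_{P_*}$, with the stated constants.
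\end{proof}

\section{Proof in the singular case}

\begin{proposition}\label{sing}
If $\kappa$ is singular and $B\not\prec A$, then $B\prec L\Gamma$.
\end{proposition}

\begin{proof}
Choose $t_n\to0$, $t_n>0$, and finite sets $\cF_n$ increasing to $\cG$. Let $P_n\supset P^{(n)}$ be given by Proposition \ref{double} for $t_n$ and $\cF_n$. We suppress the index $n$, and we write $\approx$ between two sequences whose difference tends to $0$ in the relevant $L^1$ or Hilbert norm. Elements of $A\otimes B_0$ are regarded as functions on $\tilde Z$ through $(x_t,y)$.

In Steps 1--5 we fix $u\in\cG$ and put
$$P^u=\theta_uP,\qquad P'=P\vee P^u,\qquad P''=P\vee\theta_u^{-1}P .$$
Each of these partitions contains any given $P^{(k)}$ once $n$ is large. Write $F_P=Q_P^{1/2}$, and similarly for the other partitions.

\smallskip
{\it Step 1. Replacing $u$ by a unitary of $\cB$.} For $m\in\cB$,
\begin{equation}\label{norms}
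\|mF_P\|_2=\|\pi^t(m)\xi\|\to\|\pi^0(m)\xi\| ,
\end{equation}
and the same holds for $P^u$. The commutant of $\pi^0(\cB)$ on $L^2Z$ is $\cD^\Gamma$. By Lemma \ref{dich}.$3^\circ$, the function $1-D_u^{1/2}$ is orthogonal to $\cD^\Gamma(1+D_u^{1/2})$. So the reflection in the closure of this subspace belongs to $\pi^0(\cB)''$ and sends $\xi$ to $D_u^{1/2}$. By Kaplansky's theorem there are unitaries $U^{(k)}\in\cB$ with $\pi^0(U^{(k)})\xi\to D_u^{1/2}$. Choose also non-negative $d^{(k)},d_h^{(k)}\in A\otimes B_0$ that converge in $L^2Z$ to $D_u^{1/2}$ and to $D_h^{1/2}$, for $h\in\Gamma$.

We write $U,d,d_h$ for these elements at an index $k=k_n$ tending to infinity. We let it do so slowly enough that the limits established for fixed elements of $\cB$, here and below, remain valid along it. By \eqref{norms},
\begin{equation}\label{local}
UF_{P^u}\approx dF_{P^u},\qquad u_hF_P\approx d_hF_P,\qquad u_hF_{P^u}\approx d_hF_{P^u}.
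\end{equation}
The Koopman operator of $u$ conjugates $\pi^t$ to $\pi^t\circ\theta_u$ and sends $\xi$ to $D_u^{1/2}$. So $\theta_u(Q_P)$ is the density on $M\otimes P^u$ of the vector $D_u^{1/2}\approx\pi^t(U)\xi$. The same applies to $P''$. With the Powers--St\o rmer inequality we get
\begin{equation}\label{equiv}
\theta_u(F_P)\approx UF_{P^u}U^*,\qquad\theta_u(Q_{P''})\approx UQ_{P'}U^* .
\end{equation}

\smallskip
{\it Step 2. The overlap.} Put $G_1=G_{P,P'}$ and $G_2=G_{P^u,P'}$. We show that
\begin{equation}\label{overlap}
\liminf\tr(G_1G_2)\ge e^{-38}.
\end{equation}
Let $\beta=\beta_{P^u,P'}$. Then $\beta^2$ is the conditional law, under $\tilde\kappa$, of the $P'$-atom of $y$ given $x_t$ and the $P^u$-atom of $y$. The splittings $\sigma_g\beta$ and $\theta_u\beta_{P,P''}$ have the same description, with $\tilde\kappa$ replaced by $D_g\tilde\kappa$ and $D_u\tilde\kappa$. Each of the functions $D_g$, $D_u$ is an $L^1$-limit of positive functions of $x_t$ and the $P^u$-atom. Multiplying $\tilde\kappa$ by such a function does not change the conditional law. So the first inequality in \eqref{cont} shows that
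$$|\sigma_g\beta-\beta|_{P^u}\to0,\qquad|\theta_u\beta_{P,P''}-\beta|_{P^u}\to0\qquad\text{in measure on }\tilde Z .$$
The map $\cS_\beta$ is $A\otimes P^u$-bimodular, and $\cS_\beta(u_gFu_h^*)=u_g\cS_{\sigma_g^{-1}\beta,\sigma_h^{-1}\beta}(F)u_h^*$. Therefore \eqref{schur} gives $\cS_\beta(mF_{P^u}m')\approx mG_2m'$ for all $m,m'\in\cB$. Using \eqref{schur} again, and then \eqref{equiv},
$$\theta_u(G_{P,P''})\approx\cS_\beta(\theta_uF_P)\approx UG_2U^* .$$

Let $T\in M\otimes P'$ be any projection with $\tr(TQ_{P'})\ge1/2$. For large $n$, Proposition \ref{double} gives $\|TG_1T\|_2\ge e^{-19}$. By \eqref{equiv} it also applies to $u^{-1}$ and the projection $\theta_u^{-1}(UTU^*)$, and it gives $\|TG_2T\|_2\ge e^{-19}-o(1)$.

Now let $T$ be the spectral projection of $G_1-G_2$ for $(-\infty,0]$. The off-diagonal corners of $G_1$ and $G_2$ with respect to $T$ coincide. We have $TG_1T\le TG_2T$, and the reverse inequality holds under $1-T$. Hence
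$$\tr(G_1G_2)\ge\|TG_1T\|_2^2+\|(1-T)G_2(1-T)\|_2^2 .$$
One of $T$, $1-T$ has $Q_{P'}$-mass at least $1/2$, so \eqref{overlap} follows.

\smallskip
{\it Step 3. Slowly varying weights.} For $F=\sum_gu_gF_g$ with $E(F^*F)>0$ a.e., let
$$\mathbf n(F)=\big(|F_g|\,E(F^*F)^{-1/2}\big)_{g\in\Gamma}.$$
This is a function from $\tilde Z$ to the unit sphere of $\ell^2\Gamma$. Put $f=\mathbf n(F_P)$ and $f^u=\mathbf n(F_{P^u})$.

For non-zero vectors $v,w$ and a scalar $c\ge0$ one has $\|v\|\,\big\|\frac v{\|v\|}-\frac w{\|w\|}\big\|\le2\|v-cw\|$. We apply this pointwise to the relations $F_Pu_h^*\approx F_Pd_h$ and $\theta_u(F_P)\approx UF_{P^u}d$, which follow from \eqref{local} and \eqref{equiv}. The weights $\|v\|^2$ that arise represent the fixed measures $h\tilde\kappa$ and $u\tilde\kappa$. We obtain
\begin{equation}\label{slow}
\sum_g|\sigma_h(f_{gh})-f_g|^2\to0,\qquad\|\theta_u(f)-\mathbf n(UF_{P^u})\|_{\ell^2}\to0\qquad\text{in measure.}
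\end{equation}

Next, let $a=\beta_{P,P'}\beta_{P^u,P'}=q_{P'}(q_Pq_{P^u})^{-1/2}$. The bound on $\ell$ gives
$$\tr(G_1G_2)\le\sum_g\tr\Big(\tfrac12\big(a+\sigma_g^{-1}a\big)\,|(F_P)_g|\,|(F_{P^u})_g|\Big).$$
As $F_P$ and $F_{P^u}$ are self-adjoint, the terms $a$ and $\sigma_g^{-1}a$ contribute equally. So \eqref{overlap} yields
\begin{equation}\label{overlap2}
\liminf\int\sum_gf_gf^u_g\,d\tilde\kappa\ge e^{-38}.
\end{equation}

\smallskip
{\it Step 4. States on $\cM_2$.} We use the weights $f$ to pass from the Koopman representation back to $L^2\tilde M$. The left action of $\tilde A$ and the right action of $B$ give a decomposition $L^2\tilde M=\int^\oplus\cK_z\,d\tilde\kappa(z)$, in which $\hat1$ is a field of unit vectors. For $k=1,2$ put
$$\cL_k=\int^\oplus(\ell^2\Gamma\otimes\cK_z)^{\otimes k}\,d\tilde\kappa(z).$$
The algebra $\cM_k$ acts normally on $\cL_k$ by $T(x)\otimes1$. We denote this action by a dot. For $\zeta\in\cL_1$ define $\zeta^{(2)}\in\cL_2$ by
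$$\zeta^{(2)}(z)=\zeta(z)\otimes\zeta(z)/\|\zeta(z)\| ,$$
with the value $0$ where $\zeta(z)=0$. This map preserves pointwise norms and is $3$-Lipschitz.

For a function $\varphi:\tilde Z\to\ell^2\Gamma$ and $\eta\in L^2\tilde M$, let
$$J_\varphi\eta=\sum_g\delta_g\otimes u_g\varphi_g\eta\ \in\ \ell^2\Gamma\otimes L^2\tilde M=\cL_1 .$$
Then $\|J_\varphi\hat1\|=\|\varphi\|_2$, and $J_f$ is an isometry. By \eqref{matrix}, $a\cdot J_f\eta=J_f(a\eta)$ for $a\in A$, and $u_h\cdot J_f\eta=\sum_g\delta_g\otimes u_g\sigma_h(f_{gh})u_h\eta$. So \eqref{slow} gives
\begin{equation}\label{inter}
m\cdot J_f\eta\approx J_f(m\eta),\qquad m\in\cA,\ \eta\in L^2\tilde M .
\end{equation}
Let $\zeta=J_f\hat1$ and $\zeta_u=J_{f^u}\hat1$. Let $\Sigma,\Sigma_u\in L^1(\cM_2)$ be the densities of the vector states of $\zeta^{(2)}$ and $\zeta_u^{(2)}$. Note that $\Sigma$ does not depend on $u$. We claim the following, for $m\in\cA$, $b\in B$ and $h\in\Gamma$:

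\smallskip
(i) $\Tr(\Sigma(m\otimes1))=\Tr(\Sigma(1\otimes m))\to\tau(m)$.

(ii) $\limsup\|(m\otimes1-1\otimes m)\Sigma^{1/2}\|_2\le2\|m-b\|_2$.

(iii) $\Tr(\Sigma\,1_{\{g_1^{-1}g_2=h\}})\to0$.

(iv) $\liminf\Tr(\Sigma^{1/2}\Sigma_u^{1/2})\ge c$, for an absolute constant $c>0$.

(v) If $m$ is unitary, then $\limsup\|(m\otimes m)\Sigma(m\otimes m)^*-\Sigma_u\|_1\le6\|m-u\|_2$.

\smallskip
Both traces in (i) equal $\langle m\cdot\zeta,\zeta\rangle$, so (i) follows from \eqref{inter}. Since $J_f\hat b=b(y)\zeta$, formula \eqref{inter} also shows that $(m\otimes1)\cdot\zeta^{(2)}$ and $(1\otimes m)\cdot\zeta^{(2)}$ both lie within $\|m-b\|_2+o(1)$ of $b(y)\zeta^{(2)}$. This gives (ii).

The $\delta_g$-component of $\zeta(z)$ has squared norm $\sigma_g(f_g)^2D_g$. Using $D_{gk}=D_g\sigma_g(D_k)$ and a change of variables, the trace in (iii) equals
$$\sum_g\int f_g^2\,\frac{\sigma_h(f_{gh})^2D_h}{\sum_k\sigma_k(f_{gk})^2D_k}\,d\tilde\kappa .$$
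Consider the probability measures $f_g^2\,d\tilde\kappa$ on $\Gamma\times\tilde Z$. By \eqref{slow}, for each fixed $k$ the ratio $\sigma_k(f_{gk})/f_g$ tends to $1$ in probability. So the upper limit of the trace is at most $\int D_h/(\sum_{k\in K}D_k)\,d\kappa$, for every finite $K\subset\Gamma$ containing $h$. Since $B\not\prec A$, Lemma \ref{dich}.$2^\circ$ gives (iii).

The pointwise inner products $\langle\zeta(z),\zeta_u(z)\rangle=\sum_g\sigma_g(f_gf_g^u)D_g$ are non-negative. By Cauchy--Schwarz and \eqref{overlap2},
$$\langle\zeta^{(2)},\zeta_u^{(2)}\rangle\ge\langle\zeta,\zeta_u\rangle^2\ge e^{-76}-o(1).$$
Hence $\limsup\|\Sigma-\Sigma_u\|_1\le2(1-e^{-152})^{1/2}$, and (iv) follows from the Powers--St\o rmer inequality.

\smallskip
{\it Step 5. Proof of} (v). A unitary $W$ on $\cL_1$ that normalizes $L^\infty\tilde Z$ is given by a non-singular transformation, the square root of its Radon--Nikodym derivative, and a field of unitaries between the fibers. Replacing the field by its tensor square gives a unitary $W^{(2)}$ on $\cL_2$ with $(W\zeta)^{(2)}=W^{(2)}\zeta^{(2)}$. For $W=\lambda_h\otimes u_h$ and for $W=1\otimes R_u$, the unitary $W^{(2)}$ commutes with $\cM_2$. Let $\pi'$ be the representation of $\cB$ on $\cL_2$ in which $u_h$ acts by $(\lambda_h\otimes u_h)^{(2)}$ and $a\otimes b$ by the scalar function $a(x_t)b(y)$. It commutes with $\cM_2$.

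For $F\in L^2(M\otimes P^u)$ put $\Psi(F)=(J_\varphi\hat1)^{(2)}$, where $\varphi_g=|F_g|\,q_{P^u}^{-1/2}$. This map preserves norms and is $3$-Lipschitz. Directly from the definitions,
$$\Psi(u_hF)=\pi'(u_h)\Psi(F),\qquad\Psi(aF)=\pi'(|a|)\Psi(F)\quad\text{for }a\in A\otimes P^u .$$
Now take $F=F_{P^u}$, so that $\Psi(F)=\zeta_u^{(2)}$. By \eqref{local}, $\pi'(u_h)\Psi(F)\approx\pi'(d_h)\Psi(F)$. So for a finite sum $v=\sum a_hu_h\in\cB$,
$$\|\pi'(v)\Psi(F)\|=\Big\|\sum a_hd_hF\Big\|_2+o(1)=\|vF\|_2+o(1).$$
By norm approximation, $\|\pi'(v)\Psi(F)\|=\|vF\|_2+o(1)$ for all $v\in\cB$. Applying this to $U-d$, and then using \eqref{local} and \eqref{slow}, we get
$$\pi'(U)\zeta_u^{(2)}\approx\pi'(d)\Psi(F)=\Psi(dF)\approx\Psi(UF)=(J_{\mathbf n(UF)}\hat1)^{(2)}\approx(J_{\theta_u(f)}\hat1)^{(2)} .$$
Moreover $J_{\theta_u(f)}\hat1=(1\otimes R_u)J_f\hat u$. The unitaries $\pi'(U)$ and $(1\otimes R_u)^{(2)}$ commute with $\cM_2$, so the vector state of $(J_f\hat u)^{(2)}$ has density $\approx\Sigma_u$. By \eqref{inter}, $J_f\hat u$ is within $\|m-u\|_2+o(1)$ of $m\cdot\zeta$. For unitary $m$ we have $(m\cdot\zeta)^{(2)}=(m\otimes m)\cdot\zeta^{(2)}$. This proves (v).

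\smallskip
{\it Step 6. Conclusion.} We use Section 3 with $k=2$ and $\cK=\mathbb C$. Let $\eta\in\cE$ be given by the sequence of self-adjoint vectors $\Sigma^{1/2}$. By (i), $\eta\in\cE^{\rm nor}$. By (ii) and (iii), $\eta$ lies in
$$\cE_0=\{\eta'\in\cE^{\rm nor}\cap\cE^{\rm far}:\ \pi_1(b)\eta'=\pi_2(b)\eta'\text{ for all }b\in B\}.$$
This closed subspace is $\Pi(\cG)$-invariant, because $\cG$ normalizes $B$.

Given $u\in\cG$, let unitaries $m\in\cA$ converge strongly to $u$. The vectors of $\cE$ given by the sequences $(m\otimes m)\Sigma^{1/2}(m\otimes m)^*$ then converge to $\Pi(u)\eta$. By (v) and the Powers--St\o rmer inequality, $\Pi(u)\eta$ is given by the sequence $\Sigma_u^{1/2}$. So (iv) says that $\langle\Pi(u)\eta,\eta\rangle\ge c$ for all $u\in\cG$. The element of least norm in the closed convex hull of $\Pi(\cG)\eta$ is therefore a non-zero invariant vector in $\cE_0$. It satisfies condition $(b)$ of Proposition \ref{gap}, so $B\prec L\Gamma$.
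\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
Combine Lemma \ref{dich}.$1^\circ$ with Propositions \ref{ac} and \ref{sing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every Bernoulli action is a quotient of $\Gamma\act\Omega$. So $A_1=L^\infty X$ embeds equivariantly in $A$, and $M_1=A_1\rtimes\Gamma\subset M$. Freeness on $X$ gives $A_1'\cap M=A$, hence $M_1'\cap M=\mathbb C$. Let $B\subset M_1$ be a Cartan subalgebra. The algebra $M_0$ generated by its normalizer in $M$ contains $M_1$, so Theorem \ref{tech} applies.

For a mixing action, if a diffuse subalgebra satisfies $B\prec L\Gamma$, then so does the algebra generated by its normalizer (\cite[I, Theorem 3.1]{P2}; see \cite[Section 9]{I2} for this formulation). But if unitaries $a_n\in A_1\subset M_0$ tend weakly to $0$, then $\|E_{L\Gamma}(ma_nm')\|_2\to0$ for all $m,m'\in M$. Thus $M_0\not\prec L\Gamma$, so $B\not\prec L\Gamma$, and therefore $B\prec A$.

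This means that for some finite $K\subset\Gamma$, the sums $\sum_{g\in K}\|E_A(bu_g^*)\|_2^2$ are bounded away from $0$ over the unitaries $b\in B$. The same condition expresses $B\prec A_1$ inside $M_1$. For two Cartan subalgebras of a II$_1$ factor, this relation implies unitary conjugacy (\cite[Theorem A.1]{P1}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Uniqueness of the Cartan subalgebra passes to amplifications. So any isomorphism as in the statement matches the Cartan subalgebras after an inner perturbation, and \cite{FM} applies. The last assertion follows from Gaboriau's formula $\beta_n^{(2)}(\cR_\Gamma^s)=\beta_n^{(2)}(\Gamma)/s$ (\cite{G}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The first assertion follows from Corollary \ref{cor1}. Bernoulli actions of non-amenable groups are $\mathcal U_{fin}$-cocycle superrigid in case $1^\circ$ by \cite{P3} and \cite{P4}, in case $2^\circ$ by \cite{T}, and in case $3^\circ$ by \cite{PS}. This property of a group is invariant under measure equivalence (\cite{BT}). In the absence of finite normal subgroups it implies OE superrigidity (\cite[Section 5]{P3}).
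\end{proof}

\section{Final remarks}

\noindent{\bf 9.1. The role of the hypotheses.} Non-amenability enters the proof of Theorem \ref{tech} at one place, Step 1 of Proposition \ref{gap}. The Bernoulli structure enters most strongly in Theorem \ref{infl}. There the simply transitive action of $\Gamma$ on the noise coordinates turns a sum over coordinates into a trace. It is not enough for the action to be Bernoulli on a non-amenable normal subgroup, as the Connes--Jones example shows (\cite{CJ}; see \cite[6.1]{P4}).

\medskip
\noindent{\bf 9.2. Which Bernoulli actions are superrigid.} Popa asked in \cite[6.3]{P4} for a description of the groups whose Bernoulli actions are OE superrigid. By Corollary \ref{cor2}, the corresponding question for W$^*$-superrigidity has the same answer. We do not determine this common class. Theorem \ref{main} also applies to groups outside it, such as the free groups.

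\medskip
\noindent{\bf 9.3. Other malleable actions.} Theorem \ref{main} covers the Gaussian action of any faithful subrepresentation of a multiple of the regular representation, since such an action is a free quotient of a Bernoulli action. For a general mixing representation with stable spectral gap we have no substitute for Theorem \ref{infl}, and our argument does not decide whether the Gaussian factor has a unique Cartan subalgebra.

\end{document}
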